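# Tree presentations of $\mathrm{SL}_3$ cluster variables

Claude

*Autonomous unpublished manuscript*

**Abstract.** The ring of $\mathrm{SL}_3$-invariants of a collection of vectors and covectors, such as the homogeneous coordinate ring of $\mathrm{Gr}(3,n)$, is a cluster algebra. Fomin and Pylyavskyy conjectured that its cluster monomials are exactly the invariants presented both by a non-elliptic web and by a forest. We prove that every cluster variable is presented by a tree, for all $n$ and all admissible signatures, and that every cluster monomial has both presentations, up to sign. We also show that the converse is false, already for $\mathrm{Gr}(3,9)$. The proof establishes the naturality of highest terms of webs under arbitrary mutations, and then removes the cycles of a web by means of the Hilbert–Mumford criterion.

## 1. Introduction

### 1.1. Cluster variables and trees

A *signature* is a cyclic word $\sigma$ of length $n\ge5$ in the letters $\bullet$ and $\circ$. Attach a vector $v_i\in\mathbb C^3$ to each $\bullet$ and a covector $\xi_i$ to each $\circ$, and let $R_\sigma$ be the ring of $\mathrm{SL}_3$-invariant polynomials in these arguments. For non-alternating $\sigma$, Fomin and Pylyavskyy [FP16] made $R_\sigma$ a cluster algebra. For $\sigma=\bullet^n$ this is Scott's cluster structure on $\mathrm{Gr}(3,n)$ [Sc06]. It has infinitely many cluster variables for $n\ge9$, and infinitely many quivers for $n\ge10$.

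Elements of $R_\sigma$ are encoded by tensor diagrams (§2.1). The planar diagrams without small faces are the *webs*, whose invariants form Kuperberg's basis [Ku96]. The *trees*, which may have crossings, encode the expressions formed by iterated cross products and one final pairing. A *forest* is a union of trees. According to [FP16, Conj. 10.1], the cluster monomials are exactly the invariants presented both by a web and by a forest. We decide both implications.

**Theorem 1.1** (main application). *Let $\sigma$ be non-alternating. Every cluster variable and every frozen variable of $R_\sigma$ is the invariant of a tree. Every cluster monomial is the invariant of a forest and, up to sign, of a web.*

**Theorem 1.2** (failure of the converse). *For $\sigma=\bullet\bullet\bullet\circ\bullet\circ\bullet$, and for $\mathrm{Gr}(3,9)$, there is a web invariant that is presented by a tree and is not a cluster monomial.*

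For Grassmannians, Theorem 1.1 was known for $n\le8$ by a finite check, and for $n=9$ by work of Fraser [Fr20], which relies on finite mutation type. Evidence in low degree is given in [BC+25]. Sturmfels and Whiteley [SW91] showed that every multihomogeneous integral invariant of vectors becomes a tree invariant after multiplication by a suitable product of Plücker coordinates. Theorem 1.1 says that cluster variables need no multiplier.

The invariant in Theorem 1.2 is reducible. We do not decide whether an *indecomposable* web invariant presented by a tree must be a cluster or frozen variable; see §5.3.

### 1.2. Rigid diagrams

Both theorems rest on a property that makes sense for any tensor diagram $D$, with invariant $[D]$. A *Tait coloring* assigns colors $1,2,3$ to the edges so that the three edges at each internal vertex have different colors. Its *sign* is the product, over the internal vertices, of the signs of the clockwise orders of the colors.

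**Definition 1.3.** A *level $k$ diagram over $D$* is obtained by replacing each edge by $k$ copies and each internal vertex by $k$ vertices of the same color, among which its $3k$ edge ends are distributed in arbitrary triples. We call $D$ *rigid* if it has a Tait coloring, of sign $\varepsilon$, such that
$$[\widetilde D]=\operatorname{sgn}(\widetilde D)\,(\varepsilon[D])^k\tag{1.1}$$
for all $k$ and all level $k$ diagrams $\widetilde D$ over $D$. Here $\operatorname{sgn}(\widetilde D)$ is the sign of the pulled-back coloring, or $0$ if that is not a Tait coloring.

In particular, every $k$-sheeted cover of a rigid diagram has invariant $[D]^k$.

**Theorem 1.4.** *Every cluster monomial of $R_\sigma$ is, up to sign, the invariant of a rigid web.*

**Theorem 1.5** (main theorem). *If $D$ is rigid and $[D]$ is irreducible as a polynomial over $\mathbb Z$, then $[D]$ is the invariant of a tree.*

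The method for Theorem 1.4 bears some resemblance to Kim's proof that the $\mathrm{SL}_3$ quantum trace maps, whose highest terms record the tropical coordinates of webs, are natural under flips [Ki21]. Kim breaks a flip into single mutations. He then recognizes the mutated element from its being Laurent and multiplicity-free, together with a symmetry, the $*$-structure. We treat arbitrary mutations, one at a time, in §3. A new cluster variable is a multiplicity-free binomial in the previous seed. Our symmetry is the twist, which exchanges bounds on highest and lowest terms, and the two bounds identify the binomial with a web. The same bounds then force (1.1). The web property alone is [FP16, Conj. 9.3]; we derive it on the way because we need this sharper form.

Several ideas are borrowed.

- The weighted intersection number is that of Shen, Sun and Weng [SSW23]. Filtrations of $\mathrm{SL}_3$-skein algebras by intersection numbers appear in [FS22].
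- The geometry of §2.3 goes back to [Ku96], [KK99] and [FKK13], and leading terms of webs are studied in [BD+19].
- The induction in §3 is modeled on Qin's work on pointed bases [Q17], and our pairing on the one in [KaK19]. The twist is from [MS16] and [MuS17].
- Graph covers are used to study the Bethe approximation in [V13], and trees arise from rigid honeycombs in [BCDLT10].

Theorem 1.5 is proved in §4. There, rigidity yields a flag at each vertex, and the flags tell us which edges to replace by crossings.

## 2. Webs and intersection numbers

### 2.1. Tensor diagrams and webs

We follow [FP16]. The cross product of two vectors is a covector, and conversely. We use the identities
$$a\times(b\times c)=\langle a,c\rangle b-\langle a,b\rangle c,\qquad ((y\times s)\times\xi)\times s=-\langle\xi,s\rangle\,y\times s.\tag{2.1}$$

A *tensor diagram* is a bipartite graph drawn in a disc, with crossings and vertex-free loops allowed. Its boundary vertices $1,\dots,n$ are placed clockwise and colored by $\sigma$, and its internal vertices are trivalent. Edges point from black to white. An edge at a boundary vertex is a *leg*. To decide whether a diagram is a tree, one gives each leg its own leaf.

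The invariant $[D]$ is obtained by placing a determinant at each internal vertex and contracting along the edges. Redrawing $D$ changes only the sign of $[D]$, and either sign can be achieved if $D$ has an internal vertex.

Up to signs, the *skein relations* are as follows.

- A crossing is the sum of its two crossingless resolutions.
- A loop equals $3$.
- A bigon with internal corners is twice an edge.
- A square with internal corners is the sum of its two resolutions.
- A bigon with exactly one boundary corner is $0$.

A *web* is a crossingless diagram with no closed component and none of these faces. The web invariants form a basis of $R_\sigma$ [Ku96], [FP16, §5].

The *honeycomb* $T_d$ is the triangular piece of the hexagonal lattice with $d$ edges leaving each side, all from white vertices. Coloring its edges by direction gives a Tait coloring in which each side has one color.

**Lemma 2.1.** *Let $\iota$ be the substitution $\xi=v\times v'$, which replaces a letter $\circ$ by $\bullet\bullet$. Then $\iota$ takes web invariants to web invariants, up to sign.*

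*Proof.* Replace the white boundary vertex, of degree $d$, by $T_d$ with two sides attached to $v$ and $v'$. We claim that $T_d$ computes $\pm(v\times v')^{\otimes d}$. By equivariance we may take $v=e_1$ and $v'=e_2$. The edges of color $1$ then form a matching that is forced row by row from the first side, and likewise for color $2$. So only the coloring by direction contributes.

Each face with a corner at the old vertex trades it for three internal corners, and the new faces at $v,v'$ have three internal corners. Thus the result is a web. ∎

### 2.2. The cost of a drawing

Until the end of §3 we work in $R=R_{\bullet^n}$. Write $P_{abc}$ for the Plücker coordinates, $p_i=P_{i-1,i,i+1}$ for the frozen variables, and $d_i(f)$ for the degree of $f$ in $v_i$. All elements considered are multihomogeneous.

Let $i^+$ be a boundary point between $i$ and $i+1$. For a web $u$, let $u^+$ be its rotated copy with boundary vertices at the points $i^+$. An oriented path that crosses an edge of $u^+$ pays $2$ if the edge passes from its left to its right, and $1$ otherwise. So a path running clockwise along the boundary pays $2$ for each leg.

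Pushing a path across a vertex of $u^+$ replaces a crossing of cost $2$ by two crossings of cost $1$, or the reverse. We call these moves *pushes*. Modulo $3$, the cost of a path depends only on its endpoints.

The *cost* of a diagram transverse to $u^+$ is the total cost of its edges. For a web $w$, let $I(w,u)$ be the least cost of an isotopic copy of $w$. Reflecting the disc exchanges the two arguments of $I$, so every statement about one argument has a mirror image for the other.

Let $\Sigma$ be a disc in the interior, with boundary transverse to $u^+$. A *gap* is an arc of $\partial\Sigma$ between consecutive crossings. Suppose that a gap, together with a path in $u^+$ through $s\le2$ vertices, bounds a component of $\Sigma\setminus u^+$. For $s=0,1,2$ we call the gap a *cap*, a *Y* or an *H*, and give it weight $3-s$. All other gaps have weight $0$. The two edges at the ends of a Y both point into $\Sigma$ or both point out; those of a cap or an H point in opposite ways.

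**Lemma 2.2.** *If $\Sigma$ meets $u^+$, the total weight of the gaps is at least $6$.*

*Proof.* If $u^+\cap\Sigma$ is connected, Euler's formula gives $\sum(3-s)+\sum(6-|F|)=6$. The first sum runs over the gaps, with $s$ the number of vertices along the adjacent face. The second runs over the closed faces $F$, and is at most $0$.

Otherwise there are two components, each of which meets $\partial\Sigma$ in consecutive points. Apply the formula to each. All but one of its gaps are gaps of $u^+$, and the remaining one contributes at most $3$. ∎

**Proposition 2.3.** *If a web $w$ occurs in the expansion of $[D]$, then $I(w,u)$ is at most the cost of any drawing of $D$. The same holds with $u^+$ replaced by an oriented arc.*

*Proof.* Resolving the crossings of $D$ in small discs and deleting loops does not raise the cost. Let $\Sigma$ be a face of a crossingless diagram with two or four corners, all internal. It suffices to move $\Sigma$ off $u^+$ without raising the cost. We can then apply the skein relation and use induction on the number of vertices.

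Among isotopic drawings of no greater cost, minimize first the number of vertices of $u^+$ in $\Sigma$, and then the number of crossings on $\partial\Sigma$. By minimality under pushes, every edge of $u^+$ that crosses $\partial\Sigma$ and ends at a vertex in $\Sigma$ is crossed with cost $1$.

Consider a gap containing $j$ corners of $\Sigma$. The sides of $\Sigma$ alternate in orientation. Hence an H needs $j$ odd and a Y needs $j$ even, and a Y with $j=0$ could be removed by a push.

A cap with $j\le2$ could also be removed, by moving the gap and its corners across the cap:

- for $j=0$, this deletes two crossings;
- for $j=1$, it replaces two crossings of equal cost $c$ by one of cost $3-c$;
- for $j=2$, it replaces two crossings of total cost $3$ by two such crossings outside $\Sigma$.

So every gap has weight at most $j$, and the total weight is at most $4$. By Lemma 2.2, $\Sigma$ misses $u^+$. ∎

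### 2.3. Leading terms

Fix a web $u$ and put $d_i=d_i(u)$. Let $\rho(y,y')$ be the least cost of a path between faces $y,y'$ of $u^+$. Let $L_i$ be the face containing the boundary point $i$.

**Lemma 2.4.** *Every face lies on a cheapest path from $L_1$ to some $L_j$, and on a cheapest path from some $L_j$ to $L_1$.*

*Proof.* By reflection it suffices to prove the first claim. By the congruence modulo $3$, each edge is crossed, in exactly one direction, by the last step of a cheapest path from $L_1$. If the claim fails, there is a face $F$, different from all the $L_j$, into which all these steps at its edges point.

Choose edges $e,e'$ of $F$ such that every path along $\partial F$ between them that avoids boundary vertices has at least three vertices. If $F$ has a boundary corner, take the two edges at that corner. Otherwise take opposite edges.

Start at the last common face of two cheapest paths that enter $F$ through $e$ and $e'$. We obtain a disc $\Sigma$ bounded by two cheapest paths from a common face $z$, ending with $e$ and $e'$. Among all such discs, minimize the number of vertices inside, and then the number of crossings on the boundary.

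The gap at $F$ has weight $0$. A gap inside one of the two paths is not a cap, and it is not a Y with crossings of cost $2$, since the paths are cheapest. Any other Y or H allows a push, unless it involves a last crossing. So each path contributes at most $2$, and it contributes nothing if it has only one crossing.

Suppose both paths have at least two crossings. Then the gap at $z$ is not a cap, since we could advance $z$. It is not a Y, since one of its crossings would cost $2$ and allow a push. The total weight is then at most $1+2+2$. In the remaining case it is at most $3+2$. Both bounds contradict Lemma 2.2. ∎

A Tait coloring of a level $k$ diagram over $u$ contributes a signed monomial $\prod v_{i\kappa}^{m_{i\kappa}}$ to its invariant. Let $n_\kappa(e)$ be the number of copies of $e$ with color $\kappa$. Define *height functions* $f_\kappa$ on the faces of $u^+$ by requiring that $f_\kappa(L_1)=0$, and that a crossing of $e$ of cost $1$ increases $f_\kappa$ by $k-3n_\kappa(e)$. They are well defined and satisfy
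$$f_1+f_2+f_3=0,\qquad f_\kappa(y')-f_\kappa(y)\le k\rho(y,y'),\qquad f_\kappa(L_j)=\sum_{i<j}(3m_{i\kappa}-kd_i).\tag{2.2}$$

The *profile* of the monomial is $(f_1(L_j),-f_3(L_j))_{j=2}^{n+1}$. It is linear in the exponents, and it determines them once the degrees are fixed. Put $\pi(u)=(\rho(L_1,L_j),\rho(L_j,L_1))_j$. By (2.2), every profile is at most $k\pi(u)$ coordinatewise.

**Proposition 2.5.**

1. *The web $u$ has a Tait coloring with $f_1=\rho(L_1,\cdot)$ and $f_3=-\rho(\cdot,L_1)$. We call it* canonical, *and write $m(u)$ for its monomial.*
2. *A coloring of a level $k$ diagram over $u$ has profile $k\pi(u)$ only if it is the pull-back of the canonical coloring.*
3. *Different webs have different monomials $m(u)$.*

*Proof.* Suppose a coloring has profile $k\pi(u)$. By (2.2) and Lemma 2.4, $f_1=k\rho(L_1,\cdot)$ and $f_3=-k\rho(\cdot,L_1)$ on all faces. This determines all the numbers $n_\kappa(e)$. It remains to find, for $k=1$, a coloring with profile $\pi(u)$, and to prove (3).

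For $a<b<c$, the diagonal monomial $v_{a1}v_{b2}v_{c3}$ has profile $\pi(P_{abc})$. The standard monomials $S$ in the Plücker coordinates form a basis of $R$, and their diagonal monomials are distinct. Apply the mirror image of Proposition 2.3 to the arcs between $1$ and $j$. It shows that every web $u$ in $S$ has $\pi(u)$ at most the profile of the diagonal monomial of $S$.

One of these webs, $u_S$, contains that monomial, so equality holds for it. Thus $S\mapsto u_S$ is injective. By counting dimensions in each degree, it is bijective. ∎

We normalize the sign of each web invariant so that $m(u)$ has coefficient $1$, and denote the result by $u$.

Since $u\ne0$ is invariant, it does not vanish on the locus $v_i=e_1$. So some coloring gives color $1$ to all legs at $i^+$. By (2.2), $\rho(L_i,L_{i+1})=2d_i$ and $\rho(L_{i+1},L_i)=d_i$. The canonical coloring based at $L_i$, which exists by rotation, therefore has heights
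$$f_1=\rho(L_i,\cdot),\quad f_3=-\rho(\cdot,L_i),\quad f_2(L_{i+1})=-d_i,\quad f_3(L_{i-1})=-2d_{i-1}.\tag{2.3}$$

Height functions bound costs from below. Let $H$ be a Tait-colored part of a diagram, consisting of some internal vertices and their edges. An edge of color $\kappa$ costs at least the increment of $f_\kappa$ along it. The terms at the vertices of $H$ cancel, so
$$\operatorname{cost}(H)\ \ge\sum_{\text{outer heads}}f_\kappa-\sum_{\text{outer tails}}f_\kappa.\tag{2.4}$$

### 2.4. Frozen variables and the twist

Define
$$\Lambda(w,u)=\tfrac13\Big(I(w,u)-\sum_i d_i(w)d_i(u)\Big).$$
Extend $\Lambda$ to nonzero elements by taking the maximum over the webs in their expansions. By Proposition 2.3, $\Lambda$ is *subadditive* in each argument: $\Lambda(ff',u)\le\Lambda(f,u)+\Lambda(f',u)$, and likewise on the right.

**Lemma 2.6.**

1. $I(P_{a,b,b+1},u)=\rho(L_a,L_b)+d_b(u)$. *In particular,* $3\Lambda(p_i,u)=d_{i-1}(u)-d_{i+1}(u)=-3\Lambda(u,p_i)$.
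2. *For every web $w$, the product $p_iw$ is a web. Moreover $\Lambda(p_iw,u)=\Lambda(p_i,u)+\Lambda(w,u)$, and likewise on the right.*

*Proof.* (1) Placing the vertex of the tripod next to $b$ gives the upper bound. For the lower bound, color the legs at $b,b+1,a$ by $1,2,3$. Then use (2.4) with the heights (2.3) based at $L_b$.

(2) Detach the $d$ legs of $w$ at $i$, and let $c_1,\dots,c_d$ be their white ends. Insert a path $i-1,a_0,b_1,a_1,\dots,b_d,a_d,i+1$, with the $a_l$ white and the $b_l$ black. Join each $a_l$ to $i$, and each $b_l$ to $c_l$. As in Lemma 2.1, this is a web. By (2.1), its invariant is $\pm p_iw$.

Color the path alternately $3,2$, and color the other new edges $1$. By (2.3) and (2.4), the new edges cost at least $2d_{i-1}(u)+d_i(u)+\sum_l\rho(L_i,c_l)$. Replacing them by cheapest paths from $i$ to the $c_l$ gives a drawing of $w$. So $I(p_iw,u)\ge I(p_i,u)+I(w,u)$ by Proposition 2.3. Subadditivity gives the reverse inequality. ∎

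Let $U=R[p_1^{-1},\dots,p_n^{-1}]$. By Lemma 2.6, the products of webs with Laurent monomials in the $p_i$ form a basis $\mathfrak B$ of $U$, and $\Lambda$ extends to $U$. We call the elements of $\mathfrak B$ webs as well.

The *twist* $\tau$ is the substitution $v_i\mapsto(v_{i+1}\times v_{i+2})/p_{i+1}$. It sends $p_i$ to $p_i^{-1}$. It is an automorphism of $U$, with inverse $v_i\mapsto(v_{i-2}\times v_{i-1})/p_{i-1}$.

**Proposition 2.7.** *The twist permutes $\mathfrak B$ up to signs, and $\Lambda(\tau w,u)=\Lambda(u,w)$.*

*Proof.* By Lemma 2.6 we may assume $w,u\in R$. Let $\tau_0$ be the substitution $v_i\mapsto v_{i+1}\times v_{i+2}$. Reverse the colors of $w$, and replace its boundary vertex $i$ by a honeycomb attached to $i+1$ and $i+2$. By the proof of Lemma 2.1, this is a web with invariant $\pm\tau_0w$. This proves the first claim.

Color the $i$-th honeycomb by direction, with colors $1$ and $2$ on the sides attached to $i+1$ and $i+2$. Let $c_l$ be the outer ends on its third side. By (2.4), with heights based at $L_{i+1}$, the honeycomb costs at least
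$$d_i(w)\,d_{i+1}(u)+\sum_l\rho(c_l,L_{i+1}).$$
A diagram with the same invariant attains this cost: use a separate fork for each $l$, placed next to $i+1$.

Deleting the forks leaves a drawing of $w$ with reversed edges and with its vertex $i$ at the point $i+1$. Its cost is that of $u$ against $w^+$. Proposition 2.3 and its mirror image now give
$$I(\tau_0w,u)=I(u,w)+\sum_i d_i(w)d_{i+1}(u).$$
Divide $\tau_0w$ by $\prod_ip_{i+1}^{d_i(w)}$ and apply Lemma 2.6. ∎

## 3. Naturality of leading terms under mutations

### 3.1. Natural seeds

A seed $t$ of $R$ has variables $x_1,\dots,x_m$, where $m=3n-8$ and the last $n$ are frozen. Its exchange matrix has columns $b_k\in\mathbb Z^m$. Put $\hat y_k=x^{b_k}$, which has degree zero. The exchange relations are $x_kx_k'=x^{[b_k]_+}+x^{[-b_k]_+}$.

All cluster variables lie in $R$ [Sc06], and every element of $U$ is Laurent in every seed [FZ02]. In this section, frozen exponents of cluster monomials may be negative. Write $a\preceq a'$ if $a-a'$ is a nonnegative integer combination of the $b_k$.

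**Definition 3.1.** The seed $t$ is *natural* if the following hold, where $\Lambda_t$ is the bilinear form with $\Lambda_t(e_i,e_j)=\Lambda(x_i,x_j)$.

- **(N1)** Each $x_j$ lies in $\mathfrak B$.
- **(N2)** The $b_k$ form a basis of the lattice of exponents of degree zero, and $\Lambda_t(b_k,a)=a_k=-\Lambda_t(a,b_k)$ for all $a$.
- **(N3)** There is an injection $g:\mathfrak B\to\mathbb Z^m$ such that each $u\in\mathfrak B$ equals $x^{g(u)}$ plus terms with exponents $\prec g(u)$. Moreover $\Lambda(x_j,u)=\Lambda_t(e_j,g(u))$ for all $j$.

**Theorem 3.2.** *Every seed is natural.*

We first record what naturality gives. For mutable $j$, let $x_j^\dagger$ be the element $\pm\tau^{-1}x_j$ of $\mathfrak B$. Write $\operatorname{supp}f$ for the set of exponents of $f$ in the seed $t$.

**Lemma 3.3.** *Let $t$ be natural.*

1. *The functions $\Lambda(\cdot,x_j)$ and $\Lambda(\cdot,x_j^\dagger)$ are additive on products.*
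2. *The map $g$ is bijective. The web with $g(u)=a$ occurs in $\prod_jx_j^{[a_j]_+}(x_j^\dagger)^{[-a_j]_+}$ times a frozen Laurent monomial, the product being over mutable $j$.*
3. *Suppose a web $w$ has the degree of $x^c$ and satisfies $\Lambda(w,u)\le\Lambda_t(c,g(u))$ for all $u$. Then equality holds for all $u$, and $g(w)=c$.*
4. *Every cluster monomial $x^c$ lies in $\mathfrak B$, and $\Lambda(x^c,u)=\Lambda_t(c,g(u))$.*
5. *$\Lambda(f,u)\ge\Lambda_t(a,g(u))$ for all $a\in\operatorname{supp}f$.*

*Proof.* In a linear combination of webs, a monomial $x^{g(u)}$ with $g(u)$ maximal for $\preceq$ cannot cancel. We use this in (1) and (2).

(1) The function $\Lambda_t(e_j,\cdot)$ is monotone for $\preceq$. So $\Lambda(x_j,f)$ is its maximum on $\operatorname{supp}f$, which is additive on products. By Proposition 2.7, $\Lambda(f,x_j^\dagger)=\Lambda(x_j,f)$ and $\Lambda(f,x_j)=\Lambda(x_j,\tau^{-1}f)$.

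(2) For mutable $k$,
$$g(x_j^\dagger)_k=\sum_ib_{ik}\Lambda(x_i,x_j^\dagger)=\sum_ib_{ik}\Lambda(x_j,x_i)=-\delta_{jk}.$$
So the product in (2) equals $x^a$ plus lower terms. It therefore contains a web with $g(u)=a$.

(3) Choose $u'$ with $g(u')=-g(u)$. The empty web $1$ occurs in $uu'$, so
$$0=\Lambda(w,1)\le\Lambda(w,u)+\Lambda(w,u')\le0.$$
This forces equality. Taking $u=x_j^\dagger$ gives $\Lambda_t(e_j,g(w))=\Lambda_t(e_j,c)$ for all mutable $j$. By (N2), $g(w)=c$.

(4) By subadditivity, (3) applies to every web in $x^c$.

(5) Multiply $f$ by a large cluster monomial. By (4), the Laurent expansion of the product is its web expansion. Now use subadditivity. ∎

### 3.2. The base case

Put $A_j=P_{1,2,j}$ and $B_j=P_{1,j,j+1}$. Scott's rectangles seed has mutable variables $A_j$ for $4\le j\le n-1$ and $B_j$ for $3\le j\le n-2$, with
$$\hat y(A_j)=\frac{A_{j-1}B_j}{A_{j+1}B_{j-1}},\qquad \hat y(B_j)=\frac{A_{j+1}B_{j-1}\,p_{j+1}}{A_jB_{j+1}\,p_j}.$$
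Condition (N1) is clear.

By Lemma 2.6, $I(A_j,u)=\rho(L_j,L_1)+d_1$ and $I(B_j,u)=\rho(L_1,L_j)+d_j$. So by Proposition 2.5, each $\Lambda(x_l,u)$ is a linear function $\psi_l$ of the exponent matrix $(m_{i\kappa})$ of $m(u)$. On matrices of degree zero,
$$\psi_{A_j}=-\sum_{i<j}m_{i3},\qquad\psi_{B_j}=\sum_{i<j}m_{i1},\qquad\psi_{p_j}=0.$$

The leading monomials of $\hat y(A_j)$ and $\hat y(B_j)$ are
$$\frac{v_{j-1,3}\,v_{j2}}{v_{j-1,2}\,v_{j3}}\quad\text{and}\quad\frac{v_{j-1,2}\,v_{j1}}{v_{j-1,1}\,v_{j2}}.$$
Hence $\Lambda_t(e_l,b_k)=-\delta_{lk}$.

In the other order, substituting the formulas for $I$ shows that $\sum_lb_{lk}\psi_l$ equals $m_{j3}-m_{j-1,2}$ for $x_k=A_j$, and $m_{j2}-m_{j-1,1}$ for $x_k=B_j$. Evaluating on diagonal monomials gives $\Lambda_t(b_k,e_l)=\delta_{kl}$.

The exponents of degree zero form a lattice of rank $m-n$, on which the $\psi_l$ take integer values. So the $b_k$ form a basis of it, and (N2) holds. It follows that the monomials $m(x_l)$ are multiplicatively independent.

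For each mutable $l$, order the monomials of a given degree first by $\psi_l$, and then lexicographically by profile. For all these orders and all webs $u$, the leading monomial is $m(u)$. By independence, it equals $\prod_lm(x_l)^{g_l}$ for a unique $g\in\operatorname{supp}u$, and $x^g$ has coefficient $1$. This $g$ maximizes every $\Lambda_t(e_l,\cdot)$ on $\operatorname{supp}u$, so it is the $\preceq$-largest exponent. Finally, $g$ determines $u$ by Proposition 2.5(3). This proves (N3).

### 3.3. One mutation

Let $t$ be natural, and let $t'$ be its mutation at $k$. Put $\hat y=\hat y_k$. Let $E_\pm$ be the linear involutions that fix $e_j$ for $j\ne k$ and send $e_k$ to $[\pm b_k]_+-e_k$. Thus $E_+a=E_-a+a_kb_k$.

A cluster monomial of $t'$ is
$$x'^c=x^{E_-c}(1+\hat y)^{c_k}.$$
The maximum of $\Lambda_t(\cdot,a)$ on its support is
$$\varphi_c(a)=\Lambda_t(E_-c,a)+c_k[a_k]_+.$$

**Step 1: $\Lambda(x_k',u)=\varphi_{e_k}(g(u))$.** Lemma 3.3(5) gives the inequality $\ge$. For $u=x_j$ and $u=x_j^\dagger$, equality follows from the exchange relation and Lemma 3.3(1),(4). For frozen Laurent monomials, it follows from Lemma 2.6.

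A general $u$ occurs in the product of Lemma 3.3(2). The $k$-th coordinates of the $g$-vectors of the factors have a common sign, so $\varphi_{e_k}$ is additive on them. Subadditivity gives the inequality $\le$.

**Step 2: $x'^c$ is a web, and $\Lambda(x'^c,u)=\varphi_c(g(u))$.** The formula follows from Step 1, subadditivity and Lemma 3.3(5).

Let $w$ be a web in $x'^c$, and let $E_-c+\sum_jn_jb_j$ lie in $\operatorname{supp}w$. By Lemma 3.3(2),(5), we have $\sum_jn_ja_j\le c_k[a_k]_+$ for all $a$. Thus $w=x^{E_-c}Q(\hat y)$ for a polynomial $Q$ of degree at most $c_k$. Since $w$ is Laurent in $t'$, the polynomial $(1+\hat y)^{c_k}$ divides $Q$. Comparing leading coefficients gives $w=x'^c$. In particular, (N1) holds for $t'$.

**Step 3: (N2) holds for $t'$.** By Step 2, for cluster monomials of $t'$ we have
$$\Lambda(x'^c,x'^{c'})=\Lambda_t(E_-c,E_-c').$$
So this is $\Lambda_{t'}(c,c')$. By (N2) for $t$, it also equals $\Lambda_t(E_+c,E_+c')$.

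Matrix mutation gives $E_-b_k'=-b_k$, and $E_-b_j'=b_j+[b_{kj}]_+b_k$ for $j\ne k$. Also $(E_-a)_k=-a_k$, and $(E_-a)_j=a_j+[b_{kj}]_+a_k$ for mutable $j\ne k$. Substituting these into (N2) for $t$ gives (N2) for $t'$.

**Step 4: (N3) holds for $t'$.** Let $g=g(u)$. Put $\epsilon=+1$ if $g_k\ge0$ and $\epsilon=-1$ otherwise, and set $g'=E_\epsilon g$. The map $g\mapsto g'$ is bijective. By Steps 2 and 3, $\Lambda(x'^c,u)=\Lambda_{t'}(c,g')$.

Multiply $u$ by a large cluster monomial of $t'$ and use subadditivity on the right. This shows that every exponent $a$ of $u$ in $t'$ satisfies $\Lambda_{t'}(e_j,a)\le\Lambda_{t'}(e_j,g')$ for all $j$. So $a\preceq g'$ in $t'$.

It remains to find the coefficient of $x'^{g'}$. Grade Laurent monomials by $(\Lambda_t(e_j,\cdot))_{j\ne k}$. The exchange relation is homogeneous, so $u$ has the same homogeneous components in both seeds. The component containing $x^g$ is
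$$x^gQ(\hat y)=x'^{g'}(1+\hat y^{-\epsilon})^{g_k}Q(\hat y),$$
where $Q$ is a polynomial with $Q(0)=1$. By the bound just proved, $(1+\hat y^{-\epsilon})^{g_k}Q(\hat y)$ is a polynomial in $\hat y'_k=\hat y^{-1}$. If $\epsilon=+1$, this forces $Q=1$. If $\epsilon=-1$, it forces the whole expression to be $1$. In both cases $x'^{g'}$ has coefficient $1$.

This completes the proof of Theorem 3.2. ∎

### 3.4. Rigidity for Grassmannians

*Proof of Theorem 1.4 for $\sigma=\bullet^n$.* A cluster monomial $x^c\in R$ is a web $w$, by Theorem 3.2 and Lemma 3.3(4). Let $\varepsilon$ be the sign of its canonical coloring, so that $x^c=\varepsilon[w]$.

Let $\widetilde D$ be a level $k$ diagram over $w$. Given $u$, draw $\widetilde D$ in a thin neighborhood of a cheapest drawing of $w$. Its cost is $kI(w,u)$. By Proposition 2.3, every web $w'$ in $[\widetilde D]$ satisfies
$$\Lambda(w',u)\le k\Lambda(w,u)=\Lambda_t(kc,g(u))\qquad\text{for all }u.$$
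By Lemma 3.3(3),(4), $w'=x^{kc}$. So $[\widetilde D]$ is a scalar multiple of $x^{kc}$. The scalar is the coefficient of $m(w)^k$ in $[\widetilde D]$, which is $\operatorname{sgn}(\widetilde D)$ by Proposition 2.5(2). ∎

## 4. From rigid diagrams to trees

We now prove Theorem 1.5, for an arbitrary signature. Let $\mathcal O$ be the polynomial ring over $\mathbb Z$ in the coordinates of the arguments, and let $K$ be its field of fractions. Let $D$ be rigid, with $x=[D]$ irreducible in $\mathcal O$.

An edge joining two boundary vertices contributes a factor of $x$, and then there is nothing to prove. So we assume that every edge has an internal end.

### 4.1. A flag at every vertex

We use Kempf's rational form of the Hilbert–Mumford criterion [Ke78, §4]. Let a reductive group over a perfect field $K$ act on an affine $K$-variety. Suppose that the orbit closure of a $K$-point meets a closed invariant $K$-subvariety $S$. Then some one-parameter subgroup defined over $K$ drives that point to a limit in $S$.

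The following convention treats boundary vertices uniformly. At a black boundary vertex $b$, let $f_1^b$ be its vector, and give its legs the index $1$. At a white boundary vertex $u$, let $f_3^{u*}$ be its covector, and give its legs the index $3$.

**Lemma 4.1.** *One can choose, at each internal vertex $v$, a basis $f_1^v,f_2^v,f_3^v$ of $K^3$ with determinant $1$, and a numbering of its three edges by the indices $1,2,3$, with the following properties. Let $e$ be an edge from $b$ to $u$, with index $i$ at $b$ and index $j$ at $u$. Then*
$$\langle f_{j'}^{u*},f_{i'}^b\rangle=0\qquad\text{for }i'\le i,\ j'\ge j,\ (i',j')\ne(i,j),\tag{4.1}$$
*where $*$ denotes the dual basis. Moreover, the numbers $c_e=\langle f_j^{u*},f_i^b\rangle$ satisfy $x=\pm\prod_ec_e$.*

*Proof.* Put $V_v=K^3$ at internal vertices and $V_v=K$ at boundary vertices. Consider the space of tuples $(A_e)$ with $A_e\in\operatorname{Hom}(V_b,V_u)$. It carries an action of
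$$G=\prod_{v\text{ internal}}\mathrm{SL}(V_v)\times\Big\{(t_e):\prod_et_e=1\Big\},$$
where $t_e$ rescales $A_e$. An invariant is a sum of terms that each have the same degree in all the $A_e$. By the first fundamental theorem for $\mathrm{SL}_3$, the invariants are therefore spanned by the contractions along level $k$ diagrams over $D$. Let $F$ be the contraction along $D$ itself.

Let $\zeta$ be the point whose internal edges carry identity maps and whose legs carry the boundary arguments. Let $\zeta_0$ be the point at which an edge of color $\kappa$, in the coloring of Definition 1.3, carries the matrix unit $E_{\kappa\kappa}$, and a leg of color $\kappa$ carries the $\kappa$-th basis vector or covector. Multiply one component of $\zeta_0$ by $\varepsilon x$. Then (1.1) says exactly that all invariants agree at $\zeta$ and $\zeta_0$.

The two orbit closures therefore meet. So the orbit closure of $\zeta$ meets the closed invariant set
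$$S=\{\operatorname{rank}A_e\le1\text{ for all }e,\ F=x\},$$
which contains $\zeta_0$. By Kempf's theorem, a one-parameter subgroup $\lambda$ over $K$ drives $\zeta$ to a point $\eta\in S$.

Since $F(\eta)\ne0$, the three rank one maps at an internal vertex determine a basis of $V_v$ or of its dual, up to scaling. This basis consists of weight vectors, because $\lambda$ fixes $\eta$.

Any cocharacter of $\prod\mathrm{SL}(V_v)$ that is diagonal in these bases extends to a cocharacter $\mu$ of $G$ fixing $\eta$. The condition $\prod t_e=1$ holds because each basis vector belongs to exactly one edge. Replacing $\lambda$ by $\lambda^N\mu$, with $N$ large, keeps the limit. For suitable $\mu$ it makes the three weights at each vertex distinct.

Number the basis vectors, and with them the edges, so that the weights satisfy $h_1^v>h_2^v>h_3^v$. Scale each basis to have determinant $1$. The matrix entry $\langle f_{j'}^{u*},f_{i'}^b\rangle$ of $\zeta$ has weight $h^u_{j'}-h^b_{i'}$, plus a constant depending on $e$. The entry $c_e$ has weight zero, and it is the only one that survives in $\eta$. The entries in (4.1) would have negative weight, so they vanish. Finally, $x=F(\eta)=\pm\prod c_e$. ∎

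We say that $e$ has *type* $(i,j)$. The types $(2,1)$, $(3,1)$ and $(3,2)$ do not occur, because (4.1) would make a change of basis singular. So every edge has $i=1$, or $j=3$, or type $(2,2)$.

### 4.2. Replacing edges by crossings

At a black vertex $b$, call the edge of index $1$ *outgoing*, and let it carry the vector $P_b=f_1^b$. At a white vertex $u$, call the edge of index $3$ outgoing, and let it carry the covector $Q_u=f_3^{u*}$. An edge of type $(1,3)$ is outgoing at both ends, and we call it a *root*. An edge of type $(2,2)$ is outgoing at neither end. Every other edge is outgoing at exactly one end.

Equation (4.1) gives three local rules.

**(a)** At a root $e$, we have $\langle Q_u,P_b\rangle=c_e$.

**(b)** Let $u$ be an internal white vertex that is not on an edge of type $(2,2)$. Its edges $e,e'$ of indices $1,2$ bring in $c_ef_1^u$ and a vector in $c_{e'}f_2^u+Kf_1^u$. Their cross product is $c_ec_{e'}Q_u$. Dually, at such a black vertex $b$, the two incoming covectors have cross product $\pm c_ec_{e'}P_b$.

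**(c)** Let $e$ have type $(2,2)$, running from $b$ to $u$. The change of basis along $e$ is triangular, with diagonal entries $\alpha,c_e,\beta$ whose product is $1$. The edge $e_1$ of index $1$ at $u$ brings in
$$c_{e_1}f_1^u=(c_{e_1}/\alpha)P_b.$$
The edge $e_3$ of index $3$ at $b$ brings in
$$c_{e_3}f_3^{b*}=(c_{e_3}/\beta)Q_u.$$
The product of these two scalars is $c_{e_1}c_{e_3}c_e$.

The edges of type $(2,2)$ are pairwise disjoint, since each vertex has only one edge of index $2$. For each of them, delete $e$, $b$ and $u$. Join $e_1$ to the outgoing edge of $b$, and join $e_3$ to the outgoing edge of $u$. By (c), both new strands carry the correct vector or covector, up to the indicated scalars. Call the resulting diagram $D'$.

Give each leg of $D'$ its own leaf. Then every vertex has exactly one outgoing edge, and every edge with endpoints is outgoing at one end at least. So each component $C$ of $D'$ is one of the following:

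- a vertex-free loop;
- a tree directed towards a root;
- a directed cycle with trees directed towards it.

Let $\theta_C\in K^\times$ be the product of the scalars from (a), (b) and (c) that lie on $C$. Each $c_e$ is used exactly once, so
$$x=\pm\prod_C\theta_C.\tag{4.2}$$

For a vertex-free loop, the carried vector or covector returns to itself, so $\theta_C=1$. For a tree, evaluation from the leaves gives $\theta_C=\pm[C]$.

For a cycle, the attached trees compute vectors and covectors $q_1,\ell_1,\dots,q_s,\ell_s$ with entries in $\mathcal O$, listed in cyclic order. Going once around the cycle defines the operator
$$M(y)=(\cdots((y\times q_1)\times\ell_1)\cdots\times q_s)\times\ell_s.$$
By (b) and (c), the vector carried by the cycle is an eigenvector of $M$, with eigenvalue $\pm\theta_C$. So $\theta_C$ is integral over $\mathcal O$, and hence lies in $\mathcal O$.

### 4.3. The last cycle

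All factors in (4.2) lie in $\mathcal O$, and $x$ is irreducible. So $\theta_C=\pm x$ for some $C$. If $C$ is a tree, we are done.

Otherwise, let $\theta=\pm x$ be the corresponding eigenvalue of $M$. We have $(y\times q)\times(y'\times q)=\langle y\times y',q\rangle\,q$. So the singular operator $M$ has characteristic polynomial $T(T^2-T\operatorname{tr}M+\Delta)$, where
$$\Delta=\prod_{i=1}^s\langle\ell_i,q_i\rangle\langle\ell_i,q_{i+1}\rangle,\qquad q_{s+1}=q_1.\tag{4.3}$$
Hence $\Delta=\theta(\operatorname{tr}M-\theta)$.

Suppose $\Delta=0$. Then $\theta=\operatorname{tr}M$, and one of the pairings in (4.3) vanishes. After a cyclic shift and possibly exchanging the colors, we may assume $\langle\ell_1,q_1\rangle=0$. By (2.1), $(y\times q_1)\times\ell_1=\langle\ell_1,y\rangle q_1$. Therefore
$$\theta=\big\langle\ell_1,\ (\cdots((q_1\times q_2)\times\ell_2)\cdots\times q_s)\times\ell_s\big\rangle,$$
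which is the invariant of a tree.

Suppose $\Delta\ne0$. Then $x$ divides one of the pairings in (4.3). By degree, the two trees in that pairing contain all the legs of $D$. So $s=1$. The only nonzero eigenvalue of $M$ is then $-\langle\ell_1,q_1\rangle$, which is again the invariant of a tree.

This proves Theorem 1.5. ∎

## 5. Consequences and questions

### 5.1. Arbitrary signatures

We use two published results.

- If $\sigma$ is non-alternating, the embedding $\iota$ of Lemma 2.1 identifies $R_\sigma$ with a cluster subalgebra [FP16, Thm. 8.9]. In particular, it maps cluster and frozen variables to such variables, and cluster monomials to cluster monomials.
- Cluster variables are irreducible elements of the cluster algebra [GLS13, Thm. 1.3].

Since $\mathrm{SL}_3$ is connected and has no characters, every factor of an invariant is invariant. So cluster variables are irreducible as polynomials.

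*Proof of Theorem 1.4.* Apply $\iota$ at every letter $\circ$, which embeds $R_\sigma$ in a Grassmannian. If $z$ is a cluster monomial, then $\iota z$ is, up to sign, the invariant of a rigid web $w'$, by §3.4. The map $\iota$ is injective and takes webs to webs. So $z=\pm[w]$ for a web $w$, and $w'$ is $w$ with honeycombs attached.

Restrict the coloring of $w'$ to $w$. A level $k$ diagram over $w$ extends to one over $w'$ by attaching $k$ separate copies of each honeycomb. Equation (1.1) for the extension gives (1.1) for the original diagram, because the honeycombs multiply both sides by the same sign. ∎

*Proof of Theorem 1.1.* Let $x$ be a cluster or frozen variable. Its image $\iota x$ is irreducible over $\mathbb C$, and it has a coefficient $\pm1$ by Proposition 2.5. So $x$ is irreducible over $\mathbb Z$. Theorems 1.4 and 1.5 show that it is the invariant of a tree. Superposing trees gives a forest for each cluster monomial. ∎

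### 5.2. A web presented by a tree that is not a cluster monomial

*Proof of Theorem 1.2.* The arguments are $v_1,v_2,v_3,\xi_4,v_5,\xi_6,v_7$. Put
$$\eta(y)=((((y\times v_3)\times\xi_4)\times v_5)\times\xi_6)\times v_7,\qquad M(y)=\eta(y)\times(v_1\times v_2),$$
and write $\eta_{ab}=\langle\eta(v_a),v_b\rangle$. By (2.1), $M(v_a)=\eta_{a2}v_1-\eta_{a1}v_2$. So
$$h=\operatorname{tr}M=\eta_{12}-\eta_{21}.$$
Up to sign, $h$ is the invariant of the following web. It has a hexagon $c_3,\dots,c_8$, where $c_i$ is joined to $i$ for $i\le7$, and $c_8$ is joined to a fork on $1,2$. We show that $z=h\,\eta_{22}$ has the required properties.

*It is presented by a tree.* Indeed,
$$\langle\eta(M(v_2)),v_2\rangle=\eta_{22}\eta_{12}-\eta_{21}\eta_{22}=z.$$

*Up to sign, it is a web invariant.* Surround the hexagon by the path
$$2,\ a_3,m_3,a_3',\ a_4,m_4,a_4',\ \dots,\ a_7,m_7,a_7',\ r,\ f.$$
Join $a_i$ and $a_i'$ to the boundary vertex $i$, and join $m_i$ to $c_i$ in place of the leg of $c_i$. Join $f$ to $2$ and to $c_8$, and move the fork on $1,2$ from $c_8$ to $r$.

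The internal faces are the central hexagon, the four hexagons $c_im_ia_i'a_{i+1}m_{i+1}c_{i+1}$, and the hexagon $c_7m_7a_7'rfc_8$. There is no double edge, so this is a web. Now apply the second identity in (2.1) to the five paths $a_i,m_i,a_i'$, and to the path formed by the fork, $r$ and $f$. The web separates into the diagrams of $h$ and $\eta_{22}$.

*Neither $z$ nor $-z$ is a cluster monomial.* Otherwise, unique factorization would make $h$ a scalar multiple of a cluster monomial. Its web would then be rigid, by Theorem 1.4. The connected double cover would give $\operatorname{tr}(M^2)=h^2$, that is, $\Delta=0$. But by (4.3),
$$\Delta=\langle\xi_4,v_3\rangle\langle\xi_4,v_5\rangle\langle\xi_6,v_5\rangle\langle\xi_6,v_7\rangle\,P_{123}P_{127}\ne0.$$

Replacing $\xi_4$ and $\xi_6$ by cross products gives the example in $\mathrm{Gr}(3,9)$, by Lemma 2.1 and the same argument. ∎

### 5.3. Remaining questions

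Two parts of the picture in [FP16, §10] are not settled here. The first is whether an indecomposable web invariant presented by a tree is a cluster or frozen variable. The second is whether the arborization algorithm detects cluster monomials [FP16, Conj. 10.6]. Our trees come from the flags of §4.1, and we have not shown that this algorithm finds them. We have also not determined the sign in the web presentation.

The web in §5.2 is not rigid. This suggests a replacement for the implication that Theorem 1.2 refutes.

**Question 5.1.** Is the invariant of every rigid web a cluster monomial, up to sign?
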